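\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rmk}[theo]{Remark}

\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathsf m}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A Reynolds stress approach to the controllability of the Boussinesq system with a single control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that one scalar control, acting on the temperature in an arbitrary open set, makes the two- and three-dimensional Boussinesq system with Dirichlet conditions locally exactly controllable to every smooth trajectory. No control acts on the velocity. Data at distance $\eps\le\exp(-C/T)$ from the trajectory are steered onto it in time $T$ at cost $\exp(C/T)\eps^\alpha$, for any $\alpha<1/2$. For the zero trajectory we reach $\alpha=1/2$, and we prove that both this exponent and the factor $\exp(C/T)$ are optimal in axisymmetric three-dimensional domains.

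The linearized system need not be controllable, so the proof relies on the convective term. We first control the linearized system with a fictitious localized stress. This requires an observability estimate in which the horizontal velocity is seen only through the strain tensor. We then produce this stress as the Reynolds stress of oscillating flows driven by buoyancy alone, and remove the error by a time iteration. The same argument controls the Navier--Stokes system to its trajectories with a one-component force.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

In the Boussinesq model of thermal convection, a viscous incompressible fluid carries a temperature field, and the temperature pushes the fluid vertically. We ask how far such a fluid can be steered by heating and cooling a small part of its container.

Throughout, $N\in\{2,3\}$, $\Omega\subset\mathbb R^N$ is a smooth bounded connected open set, $\omega\subset\Omega$ is nonempty and open, and $\nu,\kappa>0$. Writing $e_N$ for the vertical unit vector, we study
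\begin{equation}\label{eq:bous}
\begin{cases}
y_t-\nu\Delta y+(y\cdot\nabla)y+\nabla p=\theta e_N,\quad \dive y=0&\text{in }(0,T)\times\Omega,\\
\theta_t-\kappa\Delta\theta+y\cdot\nabla\theta=\mathbf 1_\omega v_0&\text{in }(0,T)\times\Omega,\\
y=0,\quad\theta=0&\text{on }(0,T)\times\partial\Omega,\\
y(0)=y^0,\quad\theta(0)=\theta^0&\text{in }\Omega.
\end{cases}
\end{equation}
The scalar function $v_0$ is the only control. A \emph{smooth trajectory} is a solution $(\bar y,\bar\theta)\in C^\infty([0,T_*]\times\overline\Omega)$ of the same equations with $v_0=0$; we take $T_*\le1$. Given data close to $(\bar y(0),\bar\theta(0))$, we look for $v_0$ such that
\begin{equation}\label{eq:target}
y(T)=\bar y(T),\qquad\theta(T)=\bar\theta(T).
\end{equation}
Null controllability is the case $(\bar y,\bar\theta)=(0,0)$.

\subsection{A nonlinear point of view}

Guerrero \cite{Gue06} obtained \eqref{eq:target} with $N+1$ scalar controls. Fern\'andez-Cara, Guerrero, Imanuvilov and Puel \cite{FGIP06} lowered this number to $N-1$, under a geometric condition which requires $\overline\omega$ to meet $\partial\Omega$. Carre\~no \cite{Car12} allowed an arbitrary $\omega$, still with $N-1$ controls, for targets with $\bar y=0$. He pointed out that the case $\bar y\ne0$ was open, even for the Navier--Stokes system; see also \cite{CG13,Mon19}. Temperature controls also give global approximate controllability in some planar geometries without no-slip walls \cite{NR24,Ris24}.

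On the quantitative side, the cost $\exp(C/T)$ was established for the Stokes system in \cite{CL16}, and with $N-1$ controls in \cite{CFS25}. The latter paper also reports (its reference [4]) a Carleman estimate giving this cost for the Oseen system with $N$ controls. Our starting point is the theorem of Hern\'andez-Santamar\'ia \cite{HS26}: the Boussinesq system is locally null controllable at cost $C\exp(C/T)\|(y^0,\theta^0)\|_{H^1}$, using the temperature control together with $N-2$ components of a velocity control.

The local results above are proved by controlling the linearized system. In dimension three, this method cannot remove the last velocity control. Indeed, the Stokes operator may have eigenfunctions without vertical component \cite{LZ96}, and buoyancy does not act on them. For the Navier--Stokes system, Coron and Lissy \cite{CL14} overcame this obstruction by the return method and an algebraic solvability argument, and obtained local null controllability with a one-component force. Theirs is the closest earlier result with a single control. It concerns the zero target and, as far as we know, comes with no explicit cost.

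We use the nonlinearity in another way. A vertical force can sustain a localized, rapidly oscillating flow $w$. On average, this flow acts on the fluid through the force $-\dive(w\otimes w)$, and the average of $w\otimes w$ can be any symmetric matrix field up to a pressure. A heat source can therefore imitate a stress, whatever the surrounding flow.

\subsection{Main results}

Below, $\mathbf V$ consists of the divergence-free fields of $H^1_0(\Omega)^N$. A \emph{strong solution} is one which is continuous in time with values in $H^1$ and belongs to $L^2(0,T;H^2)$. Such a solution is unique.

\begin{theo}\label{thm:main}
Let $N\in\{2,3\}$, let $(\bar y,\bar\theta)$ be a smooth trajectory, and let $\alpha\in(0,1/2)$. If $\bar y=0$ in $[0,T_*]\times\omega$, the value $\alpha=1/2$ is also allowed. There exists $C>0$ with the following property. For every $T\in(0,T_*]$ and every $(y^0,\theta^0)\in\mathbf V\times H^1_0(\Omega)$ such that
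\[
\eps:=\|y^0-\bar y(0)\|_{\mathbf V}+\|\theta^0-\bar\theta(0)\|_{H^1_0}\le\exp(-C/T),
\]
there is $v_0\in L^2(0,T;L^2(\omega))$ for which \eqref{eq:bous} has a strong solution satisfying \eqref{eq:target}, and
\begin{equation}\label{eq:cost}
\|v_0\|_{L^2(0,T;L^2(\omega))}\le\exp(C/T)\,\eps^\alpha .
\end{equation}
\end{theo}

Compared with \cite{HS26}, the velocity control is removed in dimension three, and the zero target is replaced by an arbitrary smooth trajectory in both dimensions. The order $\exp(C/T)$ is kept. The theorem also answers the question of \cite{Car12}, with one control instead of $N-1$. So does its counterpart without temperature.

\begin{theo}\label{thm:NS}
Theorem \ref{thm:main}, with the temperature omitted, holds for the system
\[
y_t-\nu\Delta y+(y\cdot\nabla)y+\nabla p=\mathbf 1_\omega v_0\,e_N,\qquad\dive y=0,\qquad y|_{\partial\Omega}=0
\]
and its smooth uncontrolled trajectories $\bar y$.
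\end{theo}

In the situations covered by \cite{HS26}, the estimate given there is linear in $\eps$, hence better than \eqref{eq:cost} for very small data. The next result shows that a linear estimate is in general impossible without the velocity control. It applies, for instance, when $\Omega$ is a ball.

\begin{theo}\label{thm:sharp}
Let $N=3$, and let $\Omega$ be invariant under the rotations about the $x_3$-axis. There exist a divergence-free field $y_*\in C_c^\infty(\Omega)^3$ and constants $c,T_1>0$ with the following properties. Suppose that $T\le1$ and that a strong solution of \eqref{eq:bous} with data $(\eps y_*,0)$ satisfies $y(T)=0$.
\begin{enumerate}
\item[(i)] If $0<\eps\le c$, then $\|v_0\|_{L^2(0,T;L^2(\omega))}\ge c\,\eps^{1/2}$.
\item[(ii)] Assume that $\Omega\setminus\overline\omega$ contains a horizontal circle centred on the axis. If $T\le T_1$ and $0<\eps\le\exp(-8c/T)$, then
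\[
\|v_0\|_{L^2(0,T;L^2(\omega))}\ge\exp(c/T)\,\eps^{1/2}.
\]
\end{enumerate}
\end{theo}

We do not know whether $\alpha=1/2$ can be reached for every trajectory. We also make no claim about the controllability of the linearized system with $v_0$ alone.

\begin{rmk}
A strong uncontrolled solution is smooth for $t>0$, by the usual bootstrap argument (see \cite{Tem82}). Letting the system evolve freely and applying Theorem \ref{thm:main} on a short final interval, we obtain local exact controllability to every strong trajectory, in every time $T>0$.
\end{rmk}

\begin{rmk}
One can also take $L^2$ data and measure $\eps$ in $L^2$. The Galerkin method for \eqref{eq:pert} below gives an uncontrolled weak solution whose distance to the trajectory is at most $C\eps$ in $L^2(0,T/2;H^1)$. At some time $t_1\le T/2$, the distance in $H^1$ is then at most $CT^{-1/2}\eps$, and Theorem \ref{thm:main} applies on $(t_1,T)$. The conclusion thus holds, with a larger $C$, for a weak solution (the unique one if $N=2$).
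\end{rmk}

\subsection{Strategy of the proof}

The first part of the proof is linear. We add to the linearized system a fictitious force $-\dive\sigma+fe_N$, with $\sigma$ symmetric and $\sigma,f$ supported in $\omega$. By duality, we must observe the adjoint state $(\varphi,\psi)$ through $\varphi_N$, $\psi$ and the symmetric gradient of $\varphi$. Horizontal rigid motions are invisible to this observation. We subtract them, eliminate the pressure by passing to the vorticity, and obtain a weakly coupled system of heat and Laplace equations without boundary conditions.

Applying Carleman inequalities to derivatives of the velocity, and handling the boundary by energy estimates, is an idea of \cite{Gue07,CG09}. To reach the order $\exp(C/T)$, we add one term to the Carleman inequality of \cite{FI96}. This term allows us to cut off a boundary layer of width comparable to $T$.

The second part replaces $(\sigma,f)$ by a true control. We write $\sigma$, up to a multiple of the identity, as a sum of positive rank-one matrices, and attach a plane wave to each of them. This device comes from convex integration \cite{DS13}. The use of fast oscillations to create missing control directions goes back, for fluids, to Agrachev and Sarychev \cite{AS06}. The specific point here is that the waves can be chosen compactly supported and driven by a vertical force, up to a negligible remainder. A stress of size $\eps$ requires waves of size $\eps^{1/2}$, which explains \eqref{eq:cost}.

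Together, the two parts reduce the distance to the target by a factor $e^{-1/\tau}$ in time $\tau$. We conclude by a time iteration of the kind used in \cite{LR95,Mil10,Mar26,HS26}.

\subsection{Outline}

Section \ref{sec:setting} collects notation and standard estimates. The observability inequality is proved in Section \ref{sec:obs}. Section \ref{sec:stress} constructs the stress controls and the oscillating flows. Theorems \ref{thm:main} and \ref{thm:NS} are proved in Section \ref{sec:nonlinear}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

\section{Functional framework and well-posedness}\label{sec:setting}

\subsection{Spaces and operators}

Let $\mathbf H$ be the closure of $\mathbf V$ in $L^2(\Omega)^N$, and let $\Pi$ be the orthogonal projection onto $\mathbf H$. The Stokes operator is $\mathbf A=-\Pi\Delta$ and the Dirichlet Laplacian is $A=-\Delta$. We set
\[
\X^0=\mathbf H\times L^2(\Omega),\qquad\X^1=\mathbf V\times H^1_0(\Omega),\qquad\X^2=D(\mathbf A)\times D(A),\qquad \X^{-1}=(\X^1)',
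\]
and
\[
\E^j=C([0,T];\X^j)\cap L^2(0,T;\X^{j+1}),\qquad j=0,1.
\]
We write $Q=(0,T)\times\Omega$, and $D\varphi=\frac12(\nabla\varphi+\nabla\varphi^{\mathsf T})$ for the strain tensor.

We always have $T\le T_*\le1$. Constants may depend on $\Omega,\omega,\nu,\kappa,\alpha$, on regularity indices, and on bounds for finitely many derivatives of $(\bar y,\bar\theta)$. They never depend on $T$. In particular, what is proved on $(0,T)$ holds, with the same constants, on every subinterval of $(0,T_*)$ of length $T$.

For $U=(u,\vartheta)$ and $V=(z,\xi)$, define
\begin{align*}
\mathcal L(t)U&=\Big(\nu\mathbf Au+\Pi\big((\bar y\cdot\nabla)u+(u\cdot\nabla)\bar y-\vartheta e_N\big),\ \kappa A\vartheta+\bar y\cdot\nabla\vartheta+u\cdot\nabla\bar\theta\Big),\\
\mathcal B(U,V)&=\big(\Pi((u\cdot\nabla)z),\ u\cdot\nabla\xi\big).
\end{align*}
In terms of $U=(y-\bar y,\theta-\bar\theta)$, system \eqref{eq:bous} reads
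\begin{equation}\label{eq:pert}
U_t+\mathcal LU+\mathcal B(U,U)=(0,\mathbf 1_\omega v_0),\qquad U(0)=U_0,
\end{equation}
and \eqref{eq:target} becomes $U(T)=0$.

\subsection{The linearized system and its adjoint}

The operator $\mathcal L(t)$ differs from $(\nu\mathbf A,\kappa A)$ by a uniformly bounded operator from $\X^1$ to $\X^0$. The standard energy method therefore shows that $U_t+\mathcal LU=F$, $U(0)=U_0$, is well posed, with
\begin{equation}\label{eq:lin}
\|U\|_{\E^j}\le C\big(\|U_0\|_{\X^j}+\|F\|_{L^2(0,T;\X^{j-1})}\big),\qquad j=0,1.
\end{equation}
The same estimates hold, backward in time, for the adjoint system with unknown $Y=(\varphi,\psi)$:
\begin{equation}\label{eq:adj}
\begin{cases}
-\varphi_t-\nu\Delta\varphi+\nabla\pi=2(D\varphi)\bar y-\psi\nabla\bar\theta,\quad\dive\varphi=0&\text{in }Q,\\
-\psi_t-\kappa\Delta\psi=\bar y\cdot\nabla\psi+\varphi_N&\text{in }Q,\\
\varphi=0,\quad\psi=0&\text{on }(0,T)\times\partial\Omega,\\
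Y(T)\in\X^0.
\end{cases}
\end{equation}
The two systems are related by
\begin{equation}\label{eq:dual}
(U(T),Y(T))_{\X^0}=(U_0,Y(0))_{\X^0}+\int_0^T\langle F,Y\rangle\,dt .
\end{equation}

\begin{lem}\label{lem:smooth}
For every $n\in\mathbb N$, there are $C,p>0$ such that the solutions of \eqref{eq:adj} satisfy
\[
\|Y\|_{C^n([0,31T/32]\times\overline\Omega)}\le CT^{-p}\|Y(T)\|_{\X^0}.
\]
\end{lem}

\begin{proof}
Put $\mathcal H^j=\bigcap_{i\le j}H^i(0,T;H^{2(j-i)}(\Omega))$. Consider \eqref{eq:adj} with zero terminal datum and an additional source in $\mathcal H^j$ which vanishes near $t=T$. All compatibility conditions hold. We differentiate up to $j$ times in $t$, apply \eqref{eq:lin}, and use elliptic regularity for $\mathbf A$ and $A$. This bounds the solution in $\mathcal H^{j+1}$ by the norm of the source in $\mathcal H^j$.

Now choose smooth functions $\chi^j$ of $t/T$ which equal $1$ for $t\le31T/32$, vanish near $t=T$, and satisfy $\chi^j=1$ on $\supp\chi^{j+1}$. The function $\chi^{j+1}Y$ solves the above problem with source $-(\chi^{j+1})_t\,\chi^jY$. Hence
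\[
\|\chi^{j+1}Y\|_{\mathcal H^{j+1}}\le C_jT^{-j-1}\|\chi^jY\|_{\mathcal H^j}.
\]
We conclude by induction and by the Sobolev embedding on $(0,\infty)\times\Omega$, after extension by zero.
\end{proof}

\subsection{The nonlinear system}

Since $H^2(\Omega)\subset L^\infty(\Omega)$ and $\dive u=0$, we have
\begin{equation}\label{eq:bil}
\|\mathcal B(U,V)\|_{L^2(0,T;\X^{j-1})}\le C\|U\|_{\E^1}\|V\|_{\E^j},\qquad j=0,1.
\end{equation}
For a divergence-free field $w\in C^1(\overline Q)$, set $\mathcal K_wV=\big(\Pi((w\cdot\nabla)z+(z\cdot\nabla)w),0\big)$.

\begin{lem}\label{lem:wp}
There is $r_0>0$ such that, if
\[
\|w\|_{L^\infty(0,T;W^{1,\infty})}\le r_0,\qquad\|V_0\|_{\X^1}+\|F\|_{L^2(0,T;\X^0)}\le r_0,
\]
then the problem
\begin{equation}\label{eq:V}
V_t+\mathcal LV+\mathcal K_wV+\mathcal B(V,V)=F,\qquad V(0)=V_0,
\end{equation}
has a unique solution in $\E^1$. Moreover,
\[
\|V\|_{\E^j}\le C\big(\|V_0\|_{\X^j}+\|F\|_{L^2(0,T;\X^{j-1})}\big),\qquad j=0,1.
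\]
\end{lem}

\begin{proof}
We have $\|\mathcal K_wV\|_{L^2(0,T;\X^0)}\le Cr_0\|V\|_{\E^0}$. By \eqref{eq:lin} and \eqref{eq:bil}, for small $r_0$ the contraction principle gives a solution satisfying the bound with $j=1$. The same inequalities with $j=0$ give the other bound, after absorbing a term $Cr_0\|V\|_{\E^0}$. Uniqueness in $\E^1$, which needs no smallness, follows from the $\X^0$ energy estimate for the difference of two solutions, because $\E^1\subset L^2(0,T;L^\infty)$.
\end{proof}

\section{An observability estimate through the strain}\label{sec:obs}

Fix a ball $\omega_0\Subset\omega$ with centre $x_0$. For a solution of \eqref{eq:adj}, put
\[
\mathcal O(t)=\|(D\varphi,\varphi_N,\psi)(t)\|_{L^2(\omega_0)},\qquad\mathcal O_T=\|\mathcal O\|_{L^2(T/8,7T/8)}.
\]
This section is devoted to the following inequality.

\begin{theo}\label{thm:obs}
There exist $C_0,K_0\ge1$ such that, for every $T\le T_*$ and every $s\ge K_0/T$, the solutions of \eqref{eq:adj} satisfy
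\begin{equation}\label{eq:obs}
\|Y(0)\|_{\X^0}\le e^{C_0s}\,\mathcal O_T+e^{-s}\|Y(T)\|_{\X^0}.
\end{equation}
\end{theo}

We shall often use that $T^{-1}\le s$ when $sT\ge1$. Thus any given quantity $CT^{-p}$ is at most $e^{s/2}$ once $sT$ is large enough. In this section, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(Q)$, and $Q_0=(0,T)\times\omega_0$.

\subsection{A Carleman inequality with an additional term}

By \cite[Lemma 1.1]{FI96} (see also \cite[Lemma 2.68]{Cor07}), there is $\eta\in C^\infty(\overline\Omega)$ such that
\[
\eta>0\ \text{ in }\Omega,\qquad\eta=0\ \text{ on }\partial\Omega,\qquad\nabla\eta\ne0\ \text{ in }\overline\Omega\setminus\omega_0.
\]
Let $M$ bound the operator norm of the Hessian $\eta''$. Fix $\lambda\ge1$ with $4\lambda|\nabla\eta|^2\ge8M+2$ in $\overline\Omega\setminus\omega_0$, and define
\[
\phi=e^{\lambda\eta}-1,\qquad B=16\big(\max\phi+3\big),\qquad\gamma(t)=B\Big(\frac tT-\frac12\Big)^2,\qquad\rho(t)=e^{-s\gamma(t)}.
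\]

\begin{lem}\label{lem:carleman}
If $sT$ is large enough, then for $d\in\{0,1/\nu,1/\kappa\}$ and $z\in C_c^\infty(Q)$,
\begin{equation}\label{eq:carleman}
s^4\|\rho z\|^2+s^3\|\rho e^{s\phi}z\|^2+s\|\rho e^{s\phi}\nabla z\|^2
\le C\|\rho e^{s\phi}(d\,z_t+\Delta z)\|^2+Cs^3\|\rho e^{s\phi}z\|_{L^2(Q_0)}^2 .
\end{equation}
\end{lem}

Without its first term, this is the classical inequality. The first term gains a factor $s$ near $\partial\Omega$, where $e^{s\phi}$ is of order one.

\begin{proof}
Set $g=\rho e^{s\phi}z$. Then $\rho e^{s\phi}(d\,z_t+\Delta z)=P_1g+P_2g$, where
\[
P_1=\Delta+s^2|\nabla\phi|^2+ds\gamma',\qquad P_2=d\,\partial_t-2s\nabla\phi\cdot\nabla-s\Delta\phi .
\]
Let $\mu=(4M+1)\lambda e^{\lambda\eta}$. Integration by parts gives
\begin{align*}
2(P_1g,P_2g)&=\iint_Q4s\,\phi''(\nabla g,\nabla g)+\big(4s^3\phi''(\nabla\phi,\nabla\phi)-s\Delta^2\phi-d^2s\gamma''\big)g^2,\\
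-(P_1g,s\mu g)&=\iint_Qs\mu|\nabla g|^2-\Big(s^3\mu|\nabla\phi|^2+\frac s2\Delta\mu+ds^2\mu\gamma'\Big)g^2 .
\end{align*}
Since $\phi''=\lambda e^{\lambda\eta}(\lambda\nabla\eta\otimes\nabla\eta+\eta'')$, we have $4\phi''+\mu I\ge I$ in $\Omega$, and
\[
4\phi''(\nabla\phi,\nabla\phi)-\mu|\nabla\phi|^2\ge\lambda e^{\lambda\eta}|\nabla\phi|^2\big(4\lambda|\nabla\eta|^2-8M-1\big)\ge c>0\quad\text{in }\Omega\setminus\omega_0 .
\]
Moreover, $|\gamma'|\le B/T$, $\gamma''=2B/T^2$, and $\|P_1g\|^2+(P_1g,s\mu g)\ge-Cs^2\|g\|^2$. Expanding $\|P_1g+P_2g\|^2$, we find
\[
\|P_2g\|^2+s\|\nabla g\|^2+cs^3\|g\|^2\le\|P_1g+P_2g\|^2+Cs^3\|g\|^2_{L^2(Q_0)}+\frac{Cs^3}{sT}\|g\|^2 .
\]
The last term is absorbed when $sT$ is large. As $\rho e^{s\phi}\nabla z=\nabla g-sg\nabla\phi$, the right-hand side of \eqref{eq:carleman} bounds $\|P_2g\|^2$ and the last two terms on the left of \eqref{eq:carleman}.

For the first term, we test $P_2g$ against $e^{-s\phi}g=\rho z$. This gives
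\[
-(P_2g,\rho z)=s^2\iint_Q|\nabla\phi|^2e^{-s\phi}g^2\ge s^2\iint_Q|\nabla\phi|^2\rho^2z^2 .
\]
Since $|\nabla\phi|$ is bounded below outside $\omega_0$, Young's inequality yields
\[
s^4\|\rho z\|^2\le C\|P_2g\|^2+Cs^4\|\rho z\|^2_{L^2(Q_0)}.
\]
Finally, $\phi$ has a positive lower bound on $\omega_0$, so $s\le Ce^{2s\phi}$ there. This completes the proof.
\end{proof}

\subsection{Removing the pressure and the rigid motions}

For a vector field $F$, we write in this section $(\curl F)_{ij}=\partial_jF_i-\partial_iF_j$. Let $Y$ solve \eqref{eq:adj}, and put $\zeta=\curl\varphi$. Fix $\beta\in C_c^\infty(\omega_0)$, radial about $x_0$, with $\int\beta=1$. Define the rigid motion
\[
r(t,x)=\int\beta\varphi(t)+R(t)(x-x_0),\qquad R(t)=\frac12\int\beta\zeta(t),
\]
and set
\[
\tilde\varphi=\varphi-r,\qquad\tilde\zeta=\curl\tilde\varphi=\zeta-2R,\qquad Z=(\tilde\zeta,\tilde\varphi,\psi).
\]

\begin{lem}\label{lem:Z}
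For each scalar component $Z_i$ of $Z$, there is $d_i\in\{0,1/\nu,1/\kappa\}$ such that
\begin{equation}\label{eq:Zeq}
|d_i\,\partial_tZ_i+\Delta Z_i|\le C\big(|Z|+|\nabla Z|+\mathcal O(t)\big)\quad\text{in }(0,7T/8)\times\Omega .
\end{equation}
In addition, at each time in this interval,
\begin{gather}
\|Z\|_{L^2(\omega_0)}\le C\mathcal O(t),\label{eq:Zloc}\\
c\|Z\|_{L^2(\Omega)}\le\|\varphi\|_{\mathbf V}+\|\psi\|_{L^2}\le C\|Z\|_{L^2(\Omega)},\qquad
\|Z\|_{H^1(\Omega)}\le C\big(\|\varphi\|_{H^2}+\|\psi\|_{H^1}\big).\label{eq:Znorm}
\end{gather}
\end{lem}

\begin{proof}
The map $\varphi\mapsto r$ is a bounded projection of $H^1(\omega_0)^N$ onto the rigid motions. Korn's inequality therefore gives $\|\tilde\varphi\|_{H^1(\omega_0)}\le C\|D\varphi\|_{L^2(\omega_0)}$, which proves \eqref{eq:Zloc}. Since $r_N=\varphi_N-\tilde\varphi_N$ is affine in $x$, we also get
\begin{equation}\label{eq:rN}
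\|r_N\|_{L^\infty(\Omega)}\le C\|r_N\|_{L^2(\omega_0)}\le C\mathcal O(t).
\end{equation}

Next, $\varphi\in\mathbf V$ implies $\int_\Omega\zeta=0$ and $\|\zeta\|_{L^2}^2=2\|\nabla\varphi\|_{L^2}^2$. As $R$ does not depend on $x$, it follows that
\[
\|\tilde\zeta\|_{L^2}^2=2\|\nabla\varphi\|_{L^2}^2+4|\Omega||R|^2.
\]
Together with $\|r\|_{H^1(\Omega)}\le C\|\varphi\|_{L^2}$, this gives \eqref{eq:Znorm}.

We turn to \eqref{eq:Zeq}. For $\psi$, it follows from \eqref{eq:adj}, the identity $\varphi_N=\tilde\varphi_N+r_N$, and \eqref{eq:rN}. For $\tilde\varphi$, it follows from $\Delta\tilde\varphi_i=\sum_j\partial_j\tilde\zeta_{ij}$.

For $\tilde\zeta$, let $F=2(D\varphi)\bar y-\psi\nabla\bar\theta$. Since $D\varphi=D\tilde\varphi$,
\[
F_i=\sum_l\big(\tilde\zeta_{il}+2\partial_i\tilde\varphi_l\big)\bar y_l-\psi\,\partial_i\bar\theta .
\]
The second derivatives of $\tilde\varphi$ cancel in the curl of $\sum_l\bar y_l\nabla\tilde\varphi_l$. Hence $|\curl F|\le C(|Z|+|\nabla Z|)$. Taking the curl of the first equation in \eqref{eq:adj}, we obtain
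\[
\tilde\zeta_t+\nu\Delta\tilde\zeta=-\curl F-2R',\qquad 2R'=-\nu\int(\Delta\beta)\,\tilde\zeta-\int\beta\,\curl F .
\]
One integration by parts in the last integral gives
\[
|R'|\le C\big(\|\tilde\zeta\|_{L^2(\omega_0)}+\|F\|_{L^2(\omega_0)}\big)\le C\mathcal O(t),
\]
and \eqref{eq:Zeq} follows.
\end{proof}

\subsection{Estimates in the boundary layer}

From now on in this section, we normalize $\|Y(T)\|_{\X^0}=1$. Let $\chi_0$ be a fixed smooth function of $t/T$, with values in $[0,1]$, supported in $(T/8,7T/8)$ and equal to $1$ on $[T/4,3T/4]$. Put $\mm=\chi_0\rho$ and $\Gamma_s=\{x\in\Omega:\phi(x)\le2/s\}$, and define
\[
X=\|\mm Z\|,\qquad X_1^2=X^2+\|\mm\nabla Z\|^2,\qquad X_\Gamma=\|\mm Z\|_{L^2((0,T)\times\Gamma_s)} .
\]
On $\supp\chi_0'$ we have $\gamma\ge\max\phi+3$, that is, $\rho e^{s\phi}\le e^{-3s}$. By Lemma \ref{lem:smooth}, for $sT$ large,
\begin{equation}\label{eq:tail}
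\iint_Q\big(|\chi_0'|+|\chi_0'|^2\big)\rho^2e^{2s\phi}|Z|^2\le CT^{-p}e^{-6s}\le e^{-5s}.
\end{equation}

\begin{lem}\label{lem:layer}
If $sT$ is large enough, then
\[
X_1^2\le C\frac sT X^2+Ce^{-5s},\qquad X_\Gamma^2\le\frac Cs\,XX_1 .
\]
\end{lem}

\begin{proof}
Let $E=\|\varphi\|_{\mathbf V}^2+\|\psi\|_{L^2}^2$. Testing the two equations of \eqref{eq:adj} against $\mathbf A\varphi$ and $\psi$ gives
\[
-E'+c\big(\|\varphi\|_{H^2}^2+\|\psi\|_{H^1}^2\big)\le CE .
\]
We multiply by $\mm^2$, integrate in time, and use \eqref{eq:Znorm}. The result is
\[
X_1^2\le C\iint_Q\big(\mm^2+|\mm\mm'|\big)|Z|^2 .
\]
Since $|\mm\mm'|\le(Bs/T)\mm^2+|\chi_0'|\rho^2$, the first estimate follows from \eqref{eq:tail}.

For $s$ large, $\Gamma_s$ does not meet $\omega_0$, so $|\nabla\phi|$ is bounded below on $\Gamma_s$. For $0<l\le2/s$, the divergence theorem applied to $|Z|^2\nabla\phi$ on $\{\phi>l\}$ gives
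\[
\int_{\{\phi=l\}}|Z|^2\,dS\le C\|Z\|_{L^2(\Omega)}\|Z\|_{H^1(\Omega)} .
\]
Integrating in $l$ by the coarea formula, and then in time against $\mm^2$, proves the second estimate.
\end{proof}

\subsection{Proof of Theorem \ref{thm:obs}}

Let $\chi\in C^\infty(\mathbb R;[0,1])$ vanish on $(-\infty,1]$ and equal $1$ on $[2,\infty)$. Put $\chi_s=\chi(s\phi)$. This function vanishes near $\partial\Omega$ and equals $1$ outside $\Gamma_s$. In $\Gamma_s$ we have
\[
|\nabla\chi_s|\le Cs,\qquad|\Delta\chi_s|\le Cs^2,\qquad e^{s\phi}\le e^2.
\]
Set
\[
J=\int_0^T\!\!\int_{\Omega\setminus\Gamma_s}\mm^2e^{2s\phi}\big(|Z|^2+|\nabla Z|^2\big).
\]
We apply Lemma \ref{lem:carleman} to each function $\chi_0\chi_sZ_i$ and add the results. Using \eqref{eq:Zeq}, \eqref{eq:Zloc} and \eqref{eq:tail}, we obtain
\[
s^4\big(X^2-X_\Gamma^2\big)+sJ\le C\big(J+s^4X_\Gamma^2+s^2X_1^2+e^{Cs}\mathcal O_T^2+e^{-5s}\big).
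\]
For $s$ large, the term $CJ$ is absorbed. By Lemma \ref{lem:layer}, $Cs^4X_\Gamma^2\le\frac12s^4X^2+C's^2X_1^2$. Using that lemma once more,
\[
s^4X^2\le C\big(s^2X_1^2+e^{Cs}\mathcal O_T^2+e^{-5s}\big)\le\frac C{sT}\,s^4X^2+Ce^{Cs}\mathcal O_T^2+Cs^2e^{-5s}.
\]
For $sT$ large, we conclude that
\[
X^2\le C\big(e^{Cs}\mathcal O_T^2+e^{-5s}\big).
\]

Finally, $\mm\ge e^{-s}$ on the interval $|t/T-1/2|\le B^{-1/2}$. By the energy estimate and \eqref{eq:Znorm}, we have $\|Y(0)\|_{\X^0}\le C\|Y(t)\|_{\X^0}\le C\|Z(t)\|_{L^2}$. Therefore
\[
\|Y(0)\|_{\X^0}^2\le CT^{-1}e^{2s}X^2\le CT^{-1}\big(e^{Cs}\mathcal O_T^2+e^{-3s}\big).
\]
This implies \eqref{eq:obs} if $K_0$ is large enough. \qed

\section{Stress controls and oscillating flows}\label{sec:stress}

We fix two smooth functions $\chi_1,\chi_2$ of $(t/T,x)$, with values in $[0,1]$ and compact support in $(T/32,31T/32)\times\omega$, such that
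\[
\chi_1=1\ \text{ on }(T/8,7T/8)\times\omega_0,\qquad\chi_2=1\ \text{ on }\supp\chi_1 .
\]

\subsection{Regular controls for the linearized system}

Consider the system
\begin{equation}\label{eq:fict}
U^{\rm lin}_t+\mathcal LU^{\rm lin}=\big(\Pi(fe_N-\dive\sigma),\,h\big),\qquad U^{\rm lin}(0)=U_0,
\end{equation}
where $\sigma$ takes values in the symmetric matrices and $f,h$ are scalar. We obtain regular controls from \eqref{eq:obs} by duality; a related use of weak observability inequalities appears in \cite{LXZ26}.

\begin{prop}\label{prop:linear}
Let $m\in\mathbb N$ and $C_1=2C_0+3$. If $sT$ is large enough, depending on $m$, then for every $U_0\in\X^0$ there are controls $(\sigma,f,h)$ of class $C^m$, supported in $\supp\chi_1$, such that
\[
\|(\sigma,f,h)\|_{C^m}\le e^{C_1s}\|U_0\|_{\X^0},\qquad\|U^{\rm lin}(T)\|_{\X^0}\le2e^{-s}\|U_0\|_{\X^0}.
\]
\end{prop}

\begin{proof}
Let $n=m+3$, so that $H^n(\mathbb R^{1+N})\subset C^m$. Put $\mathcal CY=\chi_1(D\varphi,\varphi_N,\psi)$, extended by zero to $\mathbb R^{1+N}$. By interpolation and Lemma \ref{lem:smooth}, for every $\delta>0$,
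\[
\mathcal O_T\le\|\mathcal CY\|_{L^2}\le\delta^{-1}\|\mathcal CY\|_{H^{-n}}+\delta\,CT^{-p}\|Y(T)\|_{\X^0}.
\]
We insert this in \eqref{eq:obs}, with $\delta=e^{-(C_0+2)s}$. For $sT$ large, we get
\[
\|Y(0)\|_{\X^0}\le e^{(2C_0+2)s}\|\mathcal CY\|_{H^{-n}}+2e^{-s}\|Y(T)\|_{\X^0}.
\]
Apply the Hahn--Banach theorem to the functional $(\mathcal CY,Y(T))\mapsto-(U_0,Y(0))_{\X^0}$, defined on a subspace of $H^{-n}\times\X^0$. It provides $g\in H^n$ and $U_1\in\X^0$ with
\[
\|g\|_{H^n}\le e^{(2C_0+2)s}\|U_0\|_{\X^0},\qquad\|U_1\|_{\X^0}\le2e^{-s}\|U_0\|_{\X^0},
\]
such that, for all solutions $Y$ of \eqref{eq:adj},
\[
(U_1,Y(T))_{\X^0}=(U_0,Y(0))_{\X^0}+\iint_Qg\cdot\mathcal CY .
\]
Take $(\sigma,f,h)=\chi_1g$. The last integral equals $\iint_Q(\sigma:\nabla\varphi+f\varphi_N+h\psi)$, so \eqref{eq:dual} gives $U^{\rm lin}(T)=U_1$. The $C^m$ bound follows from $\|\chi_1g\|_{C^m}\le CT^{-m}\|g\|_{H^n}$.
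\end{proof}

\subsection{Waves driven by a vertical force}

The next proposition builds a flow $w$ whose Reynolds stress imitates $\sigma$.

\begin{prop}\label{prop:waves}
Let $m\ge6$, $0<a\le1$ and $k\ge T^{-1/2}$. Let $(\sigma,f)$ be of class $C^m$ and supported in $\supp\chi_1$, with $\sigma$ symmetric and $\|(\sigma,f)\|_{C^m}\le a^2$. Then there are $w,\Theta,G$ of class $C^2$, supported in $\supp\chi_2$, such that $\dive w=0$ and, for some function $\varpi$,
\begin{equation}\label{eq:w}
w_t-\nu\Delta w+(\bar y\cdot\nabla)w+(w\cdot\nabla)\bar y+\nabla\varpi=(\Theta-f)e_N+G .
\end{equation}
They satisfy the pointwise bounds
\begin{equation}\label{eq:wsize}
|\nabla^jw|\le Ck^ja,\qquad|\nabla^j\Theta|\le Ck^{2+j}a\quad(j=0,1,2),\qquad|\Theta_t|\le Ck^4a .
\end{equation}
Moreover, at each time and for every smooth field $\varphi$,
\begin{align}
\Big|\int_\Omega G\cdot\varphi\Big|&\le Cak^{-l}\|\varphi\|_{H^l}&&\text{for }0\le l\le m-2,\label{eq:G}\\
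\Big|\int_\Omega(w\otimes w-\sigma):\nabla\varphi\Big|&\le Ca^2k^{-1}\|\varphi\|_{H^2}&&\text{if }\dive\varphi=0 .\label{eq:reynolds}
\end{align}
If $\bar y=0$ in $[0,T]\times\omega$, then $G=0$. The constant $C$ does not depend on $T,a,k,\sigma,f$.
\end{prop}

\begin{proof}
\textit{Step 1: Directions and amplitudes.}
Given an orthonormal basis $(o_i)$ of $\mathbb R^N$, let $b_1,\dots,b_{N^2}$ be the unit vectors $o_i$ and $(o_i\pm o_l)/\sqrt2$, $i<l$. The matrices $b_j\otimes b_j$ span the symmetric matrices, and their sum is $NI$. We choose the basis generically, so that $0<|b_j\cdot e_N|<1$ for every $j$.

Fix linear forms $L_j$ such that $S=\sum_jL_j(S)\,b_j\otimes b_j$ for all symmetric $S$. Let $c_*=1+\max_j\|L_j\|$, and set
\[
a_j=a\,\chi_2\sqrt{c_*+a^{-2}L_j(\sigma)} .
\]
The quantity under the square root lies in $[1,2c_*]$. Hence
\begin{equation}\label{eq:amp}
\sum_ja_j^2\,b_j\otimes b_j=\sigma+Nc_*a^2\chi_2^2\,I,\qquad|\partial_t^i\nabla^la_j|\le CT^{-i}a\quad(i+l\le m).
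\end{equation}

Let $\ell_j$ be the positive multiple of $e_N-(b_j\cdot e_N)b_j$ with $|\ell_j|=j$. Then $\ell_j\cdot b_j=0$, so the projection of $e_N$ onto $\ell_j^\perp$ is $(b_j\cdot e_N)b_j$. In other words,
\begin{equation}\label{eq:polar}
|\ell_j|^2e_N-(\ell_j\cdot e_N)\ell_j=|\ell_j|^2(b_j\cdot e_N)\,b_j .
\end{equation}

\smallskip
\textit{Step 2: The flow and the temperature.}
For a scalar function $\Psi$, let
\[
\mathcal P\Psi=\nabla\partial_N\Psi-(\Delta\Psi)\,e_N .
\]
This field is divergence free, and it is vertical up to a gradient. Define
\begin{gather*}
\Psi=\frac{\sqrt2}{k^2}\sum_j\frac{a_j\cos(k\ell_j\cdot x)}{|\ell_j|^2\,(b_j\cdot e_N)},\qquad\Xi=\Psi_t-\nu\Delta\Psi+\bar y\cdot\nabla\Psi,\\
w=\mathcal P\Psi,\qquad\Theta=f-\Delta\Xi,\qquad G=[\bar y\cdot\nabla,\mathcal P]\Psi+(w\cdot\nabla)\bar y .
\end{gather*}
Then
\[
w_t-\nu\Delta w+(\bar y\cdot\nabla)w+(w\cdot\nabla)\bar y=\mathcal P\Xi+G,
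\]
which is \eqref{eq:w} with $\varpi=-\partial_N\Xi$. Since $T^{-1}\le k^2$, \eqref{eq:amp} gives $|\partial_t^i\nabla^l\Psi|\le Ck^{2i+l-2}a$ for $i+l\le m$. This implies \eqref{eq:wsize}.

\smallskip
\textit{Step 3: The remainders.}
The field $G$ is obtained by applying to $\Psi$ a differential operator of order two in $x$, whose coefficients are derivatives of $\bar y$. In particular, $G=0$ if $\bar y$ vanishes in $[0,T]\times\omega$. In general,
\[
G=\sum_j\operatorname{Re}\big(g_je^{ik\ell_j\cdot x}\big),\qquad\|g_j(t)\|_{C^{m-2}}\le Ca,
\]
with $g_j(t)$ compactly supported in $\omega$. Integrating by parts $l$ times in the direction $\ell_j$ gives \eqref{eq:G}.

By \eqref{eq:polar}, we have $w=w_0+w_1$ with
\[
w_0=\sqrt2\sum_ja_jb_j\cos(k\ell_j\cdot x),\qquad|w_1|\le Ca/k .
\]
Thus $|w\otimes w-w_0\otimes w_0|\le Ca^2/k$. Next, $w_0\otimes w_0-\sum_ja_j^2\,b_j\otimes b_j$ is a finite sum of terms $S(t,x)\cos(k\ell\cdot x)$. Here $S(t)$ has compact support and $\|S(t)\|_{C^1}\le Ca^2$. The vector $\ell$ is either $2\ell_j$ or $\ell_j\pm\ell_l$ with $j\ne l$, so $|\ell|\ge1$. After one integration by parts, each such term contributes at most $Ca^2k^{-1}\|\varphi\|_{H^2}$ to \eqref{eq:reynolds}. The multiple of the identity in \eqref{eq:amp} contributes nothing, because $I:\nabla\varphi=\dive\varphi=0$.
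\end{proof}

\section{Proof of the controllability results}\label{sec:nonlinear}

Throughout this section, $\alpha$ is as in Theorem \ref{thm:main}.

\subsection{The basic step}

\begin{prop}\label{prop:step}
There is $C_*>0$ with the following property. Let $[t_0,t_0+\tau]\subset[0,T_*]$, $U_0\in\X^1$ and $\eps>0$ satisfy
\[
\|U_0\|_{\X^1}\le\eps,\qquad e^{C_*/\tau}\eps^\alpha\le1 .
\]
Then there is a control $v_0$ for which \eqref{eq:pert}, with $U(t_0)=U_0$, has a strong solution on $[t_0,t_0+\tau]$ satisfying
\[
\|U(t_0+\tau)\|_{\X^1}\le e^{-1/\tau}\eps,\qquad\|v_0\|_{L^2}+\|U\|_{\E^1}\le e^{C_*/\tau}\eps^\alpha .
\]
The last two norms are taken over $(t_0,t_0+\tau)$.
\end{prop}

\begin{proof}
We may assume $t_0=0$. In this proof we write $T=\tau/2$. The control acts on $(0,T)$ and vanishes on $(T,2T)$.

\smallskip
\textit{Step 1: Parameters.}
If $\alpha<1/2$, fix $m\ge6$ with $(m-3)(1-2\alpha)\ge4$. If $\alpha=1/2$, take $m=6$. Let $s=K/T$, where $K\ge1$ is a large constant independent of $\tau$ and $\eps$. Set
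\[
a^2=e^{C_1s}\eps,\qquad k=e^{(C_1+2)s}\eps^{-(1-2\alpha)/8},\qquad C_2=\tfrac92C_1+8,\qquad C_*=2K(C_2+1).
\]
The hypothesis reads $e^{(C_2+1)s}\eps^\alpha\le1$. In particular $\eps\le1$ and $k\ge e^s\ge T^{-1/2}$. Moreover,
\begin{equation}\label{eq:param}
k^4a=e^{C_2s}\eps^\alpha\le e^{-s},\qquad\frac{a^2}k\le e^{-2s}\eps .
\end{equation}
When $\alpha<1/2$, the choice of $m$ also gives $k^{m-3}a\ge1$, that is,
\begin{equation}\label{eq:param2}
ak^{-(m-2)}\le a^2/k .
\end{equation}
Proposition \ref{prop:linear} provides $(\sigma,f,h)$ with $C^m$ norm at most $a^2$, and the corresponding solution $U^{\rm lin}$ of \eqref{eq:fict}. Proposition \ref{prop:waves} then provides $w,\Theta,G$. When $\alpha=1/2$, we have $G=0$.

\smallskip
\textit{Step 2: The control.}
Let $V=(z,\xi)$ solve \eqref{eq:V} on $(0,T)$, with $V_0=U_0$ and
\[
F=\Big(\Pi\big(fe_N-G-\dive(w\otimes w)\big),\ h\Big).
\]
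By \eqref{eq:wsize}, by \eqref{eq:G} with $l=0$ and $l=1$, and since $ka\le1$,
\[
\|F\|_{L^2(0,T;\X^0)}\le C(a+ka^2)\le Ca,\qquad\|F\|_{L^2(0,T;\X^{-1})}\le C\Big(\frac ak+a^2\Big)\le C\frac ak .
\]
We also have $\|U_0\|_{\X^1}\le a^2\le a/k$ and $|w|+|\nabla w|\le Cka\le Ce^{-K}$. For $K$ large, Lemma \ref{lem:wp} therefore applies and gives
\begin{equation}\label{eq:Vsize}
\|V\|_{\E^1}\le Ca,\qquad\|V\|_{\E^0}\le Ca/k .
\end{equation}

Now define $U=(w+z,\Theta+\xi)$ and
\begin{equation}\label{eq:v0}
v_0=h+\Theta_t-\kappa\Delta\Theta+(\bar y+w+z)\cdot\nabla\Theta+w\cdot\nabla(\bar\theta+\xi).
\end{equation}
Every term in \eqref{eq:v0} is supported in $(0,T)\times\omega$. Adding \eqref{eq:w} to the first equation of \eqref{eq:V} gives the first equation of \eqref{eq:pert}. The second equation of \eqref{eq:pert} holds by the definition of $v_0$. Since $w$ and $\Theta$ vanish near $t=0$ and $t=T$, we have $U(0)=U_0$ and $U(T)=V(T)$. By \eqref{eq:wsize} and \eqref{eq:Vsize},
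\begin{equation}\label{eq:stepcost}
\|v_0\|_{L^2}+\|U\|_{\E^1}\le Ck^4a .
\end{equation}

\smallskip
\textit{Step 3: The state at time $T$.}
Let $Y$ solve \eqref{eq:adj} with $\|Y(T)\|_{\X^0}=1$. Applying \eqref{eq:dual} to $V-U^{\rm lin}$, we find
\begin{align*}
\big(V(T)-U^{\rm lin}(T),Y(T)\big)_{\X^0}
&=\iint_Q(w\otimes w-\sigma):\nabla\varphi-\iint_QG\cdot\varphi\\
&\quad+\iint_Q(w\otimes z+z\otimes w+z\otimes z):\nabla\varphi+\iint_Q\xi\,z\cdot\nabla\psi .
\end{align*}
The first two integrands vanish for $t\ge31T/32$. We estimate them by \eqref{eq:reynolds}, by \eqref{eq:G} with $l=m-2$, and by Lemma \ref{lem:smooth}. Since either $G=0$ or \eqref{eq:param2} holds, their contribution is at most $CT^{-p}a^2/k$. By \eqref{eq:Vsize}, the second line is bounded by
\[
C\big(\|w\|_{L^\infty(Q)}+\|V\|_{\E^1}\big)\|V\|_{\E^0}\|Y\|_{\E^0}\le Ca^2/k .
\]
Proposition \ref{prop:linear} and \eqref{eq:param} now give, for $K$ large,
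\begin{equation}\label{eq:L2small}
\|U(T)\|_{\X^0}\le2e^{-s}\eps+CT^{-p}e^{-2s}\eps\le3e^{-s}\eps .
\end{equation}

\smallskip
\textit{Step 4: Free evolution.}
By \eqref{eq:Vsize}, $\|U(T)\|_{\X^1}\le Ca$. Lemma \ref{lem:wp}, with $w=0$ and $F=0$, continues $U$ to $[T,2T]$. On this interval, its $\E^1$ norm is at most $Ca$ and its $\E^0$ norm is at most $C\|U(T)\|_{\X^0}$. Hence there is $t_1\in(T,2T)$ such that
\[
\|U(t_1)\|_{\X^1}\le CT^{-1/2}\|U(T)\|_{\X^0}.
\]
Applying the lemma again from time $t_1$, and using \eqref{eq:L2small}, we get for $K$ large
\[
\|U(2T)\|_{\X^1}\le CT^{-1/2}e^{-s}\eps\le e^{-s/2}\eps=e^{-K/\tau}\eps\le e^{-1/\tau}\eps .
\]
Finally, \eqref{eq:stepcost} holds on $(0,2T)$, and $Ck^4a\le e^{(C_2+1)s}\eps^\alpha=e^{C_*/\tau}\eps^\alpha$.
\end{proof}

\subsection{The time iteration}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\eps=0$, take $v_0=0$. Otherwise, set $q=1+\alpha/(C_*+1)$ and
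\[
\tau_j=T(1-q^{-1})q^{-j},\qquad t_j=\sum_{i<j}\tau_i,\qquad\eps_j=\eps\exp\Big(-\sum_{i<j}\frac1{\tau_i}\Big).
\]
Then $t_j\uparrow T$. Since $\sum_{i<j}\tau_i^{-1}=(\tau_j^{-1}-\tau_0^{-1})/(q-1)$, the choice of $q$ gives
\begin{equation}\label{eq:iter}
e^{C_*/\tau_j}\eps_j^\alpha=e^{-1/\tau_j}\Lambda,\qquad\Lambda:=e^{(C_*+1)/\tau_0}\eps^\alpha .
\end{equation}
Take $C=(C_*+1)/\big(\alpha(1-q^{-1})\big)$, so that $\Lambda=(e^{C/T}\eps)^\alpha$. The assumption $\eps\le e^{-C/T}$ means that $\Lambda\le1$.

We have $\|U(0)\|_{\X^1}\le\eps_0$. Suppose that the control has been built on $(0,t_j)$ and that $\|U(t_j)\|_{\X^1}\le\eps_j$. By \eqref{eq:iter}, Proposition \ref{prop:step} applies on $[t_j,t_{j+1}]$. It gives $\|U(t_{j+1})\|_{\X^1}\le\eps_{j+1}$ and, on that interval,
\[
\|v_0\|_{L^2}+\|U\|_{\E^1}\le e^{-1/\tau_j}\Lambda\le\tau_j\Lambda .
\]
We concatenate these pieces. Since $\sum_j\tau_j\le1$, the control belongs to $L^2(0,T;L^2(\omega))$, with norm at most $\Lambda\le e^{C/T}\eps^\alpha$. Likewise, $U\in L^2(0,T;\X^2)$, and $U(t)\to0$ in $\X^1$ as $t\uparrow T$. Thus $U$ is a strong solution of \eqref{eq:pert} on $[0,T]$ with $U(T)=0$.
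\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NS}]
Delete the scalar equations, together with $\bar\theta,\vartheta,\psi,\xi$ and $h$, from Sections \ref{sec:setting}--\ref{sec:nonlinear}. Then $Z=(\tilde\zeta,\tilde\varphi)$, and the proofs of Theorem \ref{thm:obs} and Proposition \ref{prop:linear} go through with fewer terms. Proposition \ref{prop:waves} is unchanged. In Proposition \ref{prop:step}, take $U=w+z$ and replace \eqref{eq:v0} by $v_0=\Theta$. By \eqref{eq:wsize}, this control satisfies \eqref{eq:stepcost}. The iteration is the same.
\end{proof}

\section{Optimality of the cost}\label{sec:sharp}

We now prove Theorem \ref{thm:sharp}. The trajectory is zero, and $\curl$ has its usual meaning in $\mathbb R^3$. We write $R=\|v_0\|_{L^2(0,T;L^2(\omega))}$.

\subsection{A test function which does not see the buoyancy}

Let $y_*=g(x)\,e_3\times x$, where $g\in C_c^\infty(\Omega)$ is nonzero and invariant under rotations about the axis. In case (ii), we choose $g$ supported near the given circle, so that $\supp y_*\subset\Omega\setminus\overline\omega$. Define $\varphi(t)=e^{-\nu(T-t)A}y_*$, with the Dirichlet heat semigroup acting on each component.

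If $S$ is an orthogonal map fixing $e_3$, then $S\Omega=\Omega$ and $y_*(Sx)=(\det S)\,Sy_*(x)$. By uniqueness, $\varphi(t)$ has the same symmetry. Reflections in vertical planes show that $\varphi(t)$ is azimuthal, and rotations show that its azimuthal component does not depend on the angle. Hence $\dive\varphi=0$ and $\varphi_3=0$.

We test the velocity equation of \eqref{eq:bous} against $\varphi$. The buoyancy term disappears. Using $y(T)=0$ and $(y\cdot\nabla)y=\curl y\times y+\frac12\nabla|y|^2$, we obtain
\begin{equation}\label{eq:moment}
c_0\,\eps\le\eps\,(y_*,\varphi(0))_{L^2}=\iint_Q(\curl y\times y)\cdot\varphi,\qquad c_0:=(y_*,e^{-\nu A}y_*)_{L^2}>0 .
\end{equation}
By the maximum principle, $|\varphi|\le C$.

\subsection{Proof of Theorem \ref{thm:sharp}}

(i) We may assume that $\eps$ and $R$ are small enough for Lemma \ref{lem:wp} to apply; otherwise the claim holds with a small $c$. Then $U=(y,\theta)$ satisfies $\|U\|_{\E^1}\le C(\eps+R)$. By \eqref{eq:moment}, $\eps\le C(\eps+R)^2$, which proves (i).

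\smallskip
(ii) Again suppose first that $\eps$ and $R$ are small. Let $U^\flat=(y^\flat,\theta^\flat)$ solve $U^\flat_t+\mathcal LU^\flat=(0,\mathbf 1_\omega v_0)$ with zero initial datum. By \eqref{eq:lin} and \eqref{eq:bil},
\begin{equation}\label{eq:flat}
\|U^\flat\|_{\E^1}\le CR,\qquad\|U-U^\flat\|_{\E^1}\le C(\eps+R^2).
\end{equation}
Let $O_i=\{x:\operatorname{dist}(x,\supp y_*)<i\delta\}$, where $\delta>0$ is so small that $\overline{O_3}\subset\Omega\setminus\overline\omega$.

We need the following local estimate. If $d\in\{\nu,\kappa\}$, $i\in\{1,2\}$, and $z_t-d\Delta z=F$ in $(0,T)\times O_{i+1}$ with $z(0)=0$, then
\begin{equation}\label{eq:gauss}
\|z\|_{L^2(0,T;H^1(O_i))}\le C\|F\|_{L^2((0,T)\times O_{i+1})}+Ce^{-c_1/T}\|z\|_{L^2((0,T)\times O_{i+1})},
\end{equation}
for some $c_1>0$. To see this, take $\chi\in C_c^\infty(O_{i+1})$ equal to $1$ on $O_{i+1/2}$. In $\mathbb R^3$,
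\[
(\partial_t-d\Delta)(\chi z)=\chi F-2d\dive(z\nabla\chi)+d\,z\Delta\chi .
\]
The first source is handled by the energy estimate. The other two are supported at distance at least $\delta/2$ from $O_i$. At such distances, the heat kernel and its derivatives of order at most two are $O(e^{-c_1/T})$ for $t\le T$. Duhamel's formula gives \eqref{eq:gauss}.

The function $\theta^\flat$ solves the homogeneous heat equation in $O_3$, and
\[
(\partial_t-\nu\Delta)\curl y^\flat=\curl(\theta^\flat e_3).
\]
Applying \eqref{eq:gauss} to $\theta^\flat$ and then to $\curl y^\flat$, we get
\[
\|\curl y^\flat\|_{L^2((0,T)\times O_1)}\le Ce^{-c_1/T}R .
\]
On the other hand, comparison with the heat flow in $\mathbb R^3$ gives $|\varphi|\le Ce^{-c_1/T}$ outside $O_1$, after decreasing $c_1$ if necessary. Therefore
\[
\Big|\iint_Q(\curl y^\flat\times y^\flat)\cdot\varphi\Big|\le Ce^{-c_1/T}R^2 .
\]
Combined with \eqref{eq:moment} and \eqref{eq:flat}, this yields
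\begin{equation}\label{eq:lower}
\eps\le Ce^{-c_1/T}R^2+C(\eps+R^2)(\eps+R).
\end{equation}

Take $c\le c_1/4$, small enough for (i) to hold. Suppose that $\eps\le e^{-8c/T}$ and $R<e^{c/T}\eps^{1/2}$. Then $R\le e^{-3c/T}$, so the smallness assumed above holds for small $T$. Inequality \eqref{eq:lower} gives
\[
\eps\le C\big(e^{-2c/T}+e^{-c/T}\big)\eps,
\]
which is impossible when $T$ is small. This proves (ii). \qed

\begin{thebibliography}{FGIP06}
\small

\bibitem[AS06]{AS06} A.~A. Agrachev and A.~V. Sarychev. Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing. \emph{Comm. Math. Phys.}, 265:673--697, 2006.

\bibitem[Car12]{Car12} N. Carre\~no. Local controllability of the $N$-dimensional Boussinesq system with $N-1$ scalar controls in an arbitrary control domain. \emph{Math. Control Relat. Fields}, 2:361--382, 2012. arXiv:1201.1871.

\bibitem[CG13]{CG13} N. Carre\~no and S. Guerrero. Local null controllability of the $N$-dimensional Navier--Stokes system with $N-1$ scalar controls in an arbitrary control domain. \emph{J. Math. Fluid Mech.}, 15:139--153, 2013.

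\bibitem[CFS25]{CFS25} F.~W. Chaves-Silva, M.~G. Ferreira-Silva, and D.~A. Souza. Optimal cost for the null controllability of the Stokes system with controls having $n-1$ components and applications. arXiv:2512.04721, 2025.

\bibitem[CL16]{CL16} F.~W. Chaves-Silva and G. Lebeau. Spectral inequality and optimal cost of controllability for the Stokes system. \emph{ESAIM Control Optim. Calc. Var.}, 22:1137--1162, 2016.

\bibitem[Cor07]{Cor07} J.-M. Coron. \emph{Control and Nonlinearity}. American Mathematical Society, 2007.

\bibitem[CG09]{CG09} J.-M. Coron and S. Guerrero. Null controllability of the $N$-dimensional Stokes system with $N-1$ scalar controls. \emph{J. Differential Equations}, 246:2908--2921, 2009.

\bibitem[CL14]{CL14} J.-M. Coron and P. Lissy. Local null controllability of the three-dimensional Navier--Stokes system with a distributed control having two vanishing components. \emph{Invent. Math.}, 198:833--880, 2014.

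\bibitem[DS13]{DS13} C. De Lellis and L. Sz\'ekelyhidi, Jr. Dissipative continuous Euler flows. \emph{Invent. Math.}, 193:377--407, 2013.

\bibitem[FGIP06]{FGIP06} E. Fern\'andez-Cara, S. Guerrero, O.~Yu. Imanuvilov, and J.-P. Puel. Some controllability results for the $N$-dimensional Navier--Stokes and Boussinesq systems with $N-1$ scalar controls. \emph{SIAM J. Control Optim.}, 45:146--173, 2006.

\bibitem[FI96]{FI96} A.~V. Fursikov and O.~Yu. Imanuvilov. \emph{Controllability of Evolution Equations}. Lecture Notes Series 34, Seoul National University, 1996.

\bibitem[Gue06]{Gue06} S. Guerrero. Local exact controllability to the trajectories of the Boussinesq system. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 23:29--61, 2006.

\bibitem[Gue07]{Gue07} S. Guerrero. Controllability of systems of Stokes equations with one control force: existence of insensitizing controls. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 24:1029--1054, 2007.

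\bibitem[HS26]{HS26} V. Hern\'andez-Santamar\'ia. A Lebeau--Robbiano approach to the controllability of the Boussinesq system with a reduced number of controls. arXiv:2608.12815, 2026.

\bibitem[LR95]{LR95} G. Lebeau and L. Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations}, 20:335--356, 1995.

\bibitem[LZ96]{LZ96} J.-L. Lions and E. Zuazua. A generic uniqueness result for the Stokes system and its control theoretical consequences. In \emph{Partial Differential Equations and Applications}, pages 221--235. Dekker, 1996.

\bibitem[LXZ26]{LXZ26} Z. Liu, S. Xiang, and Z. Zhang. Exponential mixing for the stochastic Navier--Stokes equation with localized noise. arXiv:2608.28964, 2026.

\bibitem[Mar26]{Mar26} F. Marbach. Time-iteration methods for controllability. arXiv:2602.19272, 2026.

\bibitem[Mil10]{Mil10} L. Miller. A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups. \emph{Discrete Contin. Dyn. Syst. Ser. B}, 14:1465--1485, 2010.

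\bibitem[Mon19]{Mon19} C. Montoya. Remarks on local controllability for the Boussinesq system with Navier boundary condition. arXiv:1907.00254, 2019.

\bibitem[NR24]{NR24} V. Nersesyan and M. Rissel. Global controllability of Boussinesq flows by using only a temperature control. arXiv:2404.09903, 2024.

\bibitem[Ris24]{Ris24} M. Rissel. Global controllability of Boussinesq channel flows only through the temperature. arXiv:2411.02200, 2024.

\bibitem[Tem82]{Tem82} R. Temam. Behaviour at time $t=0$ of the solutions of semi-linear evolution equations. \emph{J. Differential Equations}, 43:73--92, 1982.

\end{thebibliography}

\end{document}
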